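# Distance-Preserving Minors of Graphs with Small Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** A distance-preserving minor of a graph with $k$ terminals is a re-weighted minor with exactly the same terminal distances. Krauthgamer and Zondiner showed that $O(k^4)$ vertices always suffice, and that a $k\times k$ grid can require $\Omega(k^2)$. We prove that graphs with the same treewidth as this grid, namely $k$, can require $k^{4-o(1)}$ vertices. It follows that for treewidth $p\le k$ the worst-case size is $p^{3-o(1)}k$. This settles the exponent of $p$, which was known to lie between $1$ and $3$. For planar graphs we prove a lower bound of $\Omega(k^3)$ at treewidth $k$, and of $\Omega(p^2k)$ at every treewidth $p\le k^{3/2-\varepsilon}$.

## 1 Introduction

Vertex sparsification replaces a large graph by a small one that agrees with it on a designated set of vertices, the *terminals*. For distances, a clique on the terminals always does the job, but it forgets the structure of the graph. Krauthgamer and Zondiner [KZ12] (see also the journal version with Nguyen [KNZ14]) therefore required the small graph to be a minor.

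**Definition 1.1** ([KZ12])**.** Let $G$ be a graph with nonnegative edge lengths and a set $R$ of terminals. A *distance-preserving minor* of $G$ is a minor $G'$ that retains the terminals and has its own nonnegative edge lengths, such that $d_{G'}(s,t)=d_G(s,t)$ for all $s,t\in R$. For a graph family $\mathcal F$, let $f^*(k,\mathcal F)$ be the least number such that every graph in $\mathcal F$, with any lengths and any $k$ terminals, has a distance-preserving minor with at most that many vertices.

Let $\mathsf{Treewidth}(p)$ be the family of graphs of treewidth at most $p$. The naive algorithm keeps one shortest path per terminal pair and suppresses non-terminals of degree two. It is shown in [KZ12] that this leaves $O(k^4)$ vertices in general, and $O(p^3k)$ vertices when the treewidth is $p$.

The main theorem of [KZ12] is a lower bound of $\Omega(k^2)$. It is proved on a $k\times k$ grid, which is planar and has treewidth $k$. Disjoint copies of such grids give $\Omega(pk)$ for treewidth $p$. Both lower bounds thus rest on one example, which suggests the following question.

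**Question 1.2.** How large must a distance-preserving minor be for a graph with $k$ terminals and treewidth at most $k$?

The bound on the treewidth is a real obstacle. The natural way to force $k^4$ vertices is to let $k^2$ disjoint shortest paths cross $k^2$ other disjoint shortest paths, but this creates treewidth $\Omega(k^2)$. At treewidth $k$, the paths have to pass repeatedly through separators of $O(k)$ vertices. After each such passage they must be forced apart again, using only $k$ terminals in total.

### 1.1 Our Results

Our main result answers Question 1.2 up to a factor of $k^{o(1)}$.

**Theorem 1.3.** *For every $k$ there is a graph with $k$ terminals and treewidth at most $k$, all of whose distance-preserving minors have at least $k^4/2^{O(\sqrt{\log k})}$ vertices. The graph becomes planar when its terminals are deleted.*

Consequently, the naive algorithm is nearly optimal in the worst case for every treewidth.

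**Theorem 1.4.** *For all $k\ge p\ge 2$,*
$$p^3k/2^{O(\sqrt{\log p})}\ \le\ f^*(k,\mathsf{Treewidth}(p))\ \le\ O(p^3k).$$

The upper bound here is that of [KZ12]. A variant of our construction is itself planar.

**Theorem 1.5.** *For every fixed $0<\varepsilon<1$ and all $1\le p\le k^{3/2-\varepsilon}$,*
$$f^*(k,\mathsf{Planar}\cap\mathsf{Treewidth}(p))\ \ge\ \Omega(p^2k).$$

The table compares these bounds with those of [KZ12].

| Graph family | Lower bound in [KZ12] | New lower bound | Upper bound in [KZ12] |
|---|---|---|---|
| Treewidth $k$ | $\Omega(k^2)$ | $k^{4-o(1)}$ | $O(k^4)$ |
| Treewidth $p\le k$ | $\Omega(pk)$ | $p^{3-o(1)}k$ | $O(p^3k)$ |
| Planar, treewidth $k$ | $\Omega(k^2)$ | $\Omega(k^3)$ | $O(k^4)$ |
| Planar, treewidth $p\le k$ | $\Omega(pk)$ | $\Omega(p^2k)$ | $O(p^3k)$ |

The proof has two ingredients. The first is a recursive planar drawing of $k^{2-o(1)}$ shortest paths, with small separators at every scale and about $k^2$ marked vertices. Any minor that keeps the marks on the correct sides of the paths must be large. There are far too many marks to make them terminals. The second ingredient is a pigeonhole argument by which $O(\log k)$ terminals control nearly $k$ marks at once.

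### 1.2 Related Work

An $\Omega(k^4)$ bound appears in [KZ12] for a restricted kind of minor, which may not decrease the distance between any two surviving vertices. Its proof counts crossings of shortest paths, as ours does.

A *planar emulator* is a planar graph with the right terminal distances that need not be a minor. Chang and Ophelders [CO20] and Goranci, Henzinger and Peng [GHP20] constructed planar emulators of size $O(k^2)$ when the terminals lie on one face. Li, Tan and Zhang [LTZ25] obtained $O(f^2k^2)$ for $f$ faces. For approximate distances, see [CGH16, CKT22].

We use the half-grids of [CO20, GHP20] as building blocks. We certify that two paths are disjoint by the four-point inequality studied under the name *repelling pairs* in [CT26, CPT26]. Our recursive grouping of paths is inspired by the constructions of long monotone paths in arrangements by Matoušek [Mat91] and Balogh et al. [BRS+04].

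## 2 Review of Standard Tools

We view a minor as a family of disjoint connected *branch sets*, each containing at most one terminal. By an infinitesimal perturbation of the lengths, shortest paths in any graph can be chosen *consistently*, so that any two are disjoint or intersect in a common subpath (see [CE06]).

**Lemma 2.1.** *If $d(s,t')+d(s',t)>d(s,t)+d(s',t')$, then every shortest $s$–$t$ path is vertex-disjoint from every shortest $s'$–$t'$ path.*

*Proof.* Otherwise, exchanging the tails of the two paths at a common vertex contradicts the inequality. ∎

**Lemma 2.2.** *Let $x_1,\dots,x_s$ be points in cyclic order on the boundary of a rectangle. Consider a multiset of partitions of these points into two cyclic intervals. There is a graph of treewidth at most $s$, drawn in the rectangle and meeting its boundary exactly in the vertices $x_1,\dots,x_s$, in which $d(x_i,x_j)$ is the number of partitions that separate $x_i$ from $x_j$.*

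*Proof.* Take the half-grid on $\{(i,j):1\le i\le j\le s\}$, with $(i,i)$ placed at $x_i$. Each partition has a side whose indices form an ordinary interval $I$. For each partition, add $1$ to the length of every edge that has exactly one endpoint in $I\times I$.

Every path from $x_i$ to $x_j$ pays for each partition that separates them. The path from $(i,i)$ straight to $(i,j)$ and then straight to $(j,j)$ pays once for each of these, and for no other partition. ∎

## 3 A Planar Graph with Small Separators

The construction depends on a prime $q\ge17$ and integers $m,h\ge1$. Theorem 1.3 uses only $m=1$. Write $[n]=\{0,\dots,n-1\}$, and put
$$r=\frac{q-1}2,\qquad n_j=2(2qm)^{h-j},\qquad W_j=(qm^2)^j\quad(0\le j\le h),\qquad N=n_0 .$$

### 3.1 Boxes and Wires

We draw $N^2$ $x$-monotone polygonal curves, called *wires*. Numbered points on a vertical segment always lie in its interior and are numbered upward from $0$.

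A *box of level $j$* is an axis-parallel rectangle that is crossed by wires in the following pattern, where $n=n_j$ and $W=W_j$. There is one wire for each triple $(u,v,w)\in[n]^2\times[W]$. It enters at point $Wu+w$ of the left side and leaves at point $Wv+w$ of the right side. The $W$ wires with the same $(u,v)$ form a *ribbon*, and $w$ is the *lane* of the wire.

We start from one box of level $0$, the *root*, and draw the wires inside each box recursively. A box contains several equally spaced vertical segments of full height, its *columns*. Each column assigns to each ribbon an integer $g(u,v)\ge0$, its *gate*. The wire $(u,v,w)$ crosses the column at point $Wg(u,v)+w$. Between every two consecutive gates, halfway between the points $Wg-1$ and $Wg$, we place a *mark*.

A box of level $h$ is a *leaf*. It has $n=2$ and two columns, the first with $g=u$ and the second with $g=v$.

Now let $j<h$, and write $n'=n_{j+1}$ and $W'=W_{j+1}$. Decompose
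$$u=ma+\alpha,\qquad v=qmb+\delta\qquad(\alpha\in[m],\ \delta\in[qm]).$$
We call $b$ the *slope* of the wire. The box has columns $1,\dots,r$, with gates
$$g_i=qm^2(a+ib)+qm\alpha+\delta=qmu+v+(im-1)qmb. \tag{1}$$
Put $w'=W(qm\alpha+\delta)+w$. The triples $(a,b,w')\in[2qn']\times[2n']\times[W']$ also label the wires of the box bijectively, and a wire crosses column $i$ at point
$$W'(a+ib)+w'. \tag{2}$$
In particular, the ribbons of one slope occupy consecutive gates, one ribbon per gate, in the same order on all columns.

For $2\le i\le r-2$, call the area between columns $i$ and $i+1$ *slab $i$*. In this slab, assign to each wire the numbers
$$y=a+ib,\qquad y'=a+(i+1)b-n',\qquad \beta=\Big\lfloor\frac{y-i^2}{n'}\Big\rfloor+\Big\lfloor\frac{y'-i^2}{n'}\Big\rfloor .$$
The shift by $i^2$ will matter only in Lemma 4.3. Wires with equal $\beta$ form a *block*.

Give each block a rectangle in the interior of the box that spans the middle third of the slab. These rectangles are disjoint and are stacked upward in order of $\beta$. The wires of a block enter its rectangle in the order of their points on column $i$, and leave it in the order of their points on column $i+1$. Wires that share a point on the column also share their point on the rectangle.

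Since $|y-y'|\le n'$, the two floors are equal whenever $\beta$ is even. A block with even $\beta$ therefore consists of the wires with $y,y'\in o+[n']$, for some *offset* $o\equiv i^2\pmod{n'}$. Suppose that
$$qn'\le o\le(2q-1)n'. \tag{3}$$
Then each triple $(u',v',w')\in[n']^2\times[W']$ equals $(y-o,\,y'-o,\,w')$ for exactly one wire, namely the one with
$$b=v'-u'+n'\in[2n'],\qquad a=o+u'-ib\in[2qn'].$$
By (2), the rectangle of this block is a box of level $j+1$. We call it a *child* and recurse in it. Everywhere outside the children, wires run straight between their prescribed points.

We record three counts.

* Each slab has $q-1$ or $q$ children. Hence each non-leaf box has between $q^2/4$ and $q^2$ children.
* A column of level $j$ has fewer than $2qmn_j$ gates.
* The columns lie on at most $2q^h\le N$ vertical lines, and columns of different levels lie on different lines.

**Lemma 3.1.** *For any two wires, the sign ($-$, $0$ or $+$) of their height difference is a monotone function of the $x$-coordinate.*

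*Proof.* We prove this inside each box, by induction from the leaves, where it is clear.

Consider two distinct wires of a non-leaf box. Suppose the first is weakly above the second on both sides of the box. Then its $u$ and its $v$ are at least as large. By (1), $g_i$ is strictly increasing in $u$ and in $v$. So the first wire has either a higher gate on every column, or the same ribbon and a higher lane. In both cases it is strictly higher on every column.

Now list the signs on the left side, on the columns, and on the right side.

* If the slopes are equal, then by (2) all columns have the same sign. The list is monotone, either because the two sides have opposite signs or by the previous paragraph.
* If the first wire has the larger slope, then the sign on the right is $+$, and the column signs are nondecreasing by (2). If the sign on the left is not $-$, all column signs are $+$. The list is again monotone.

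It remains to look inside a slab. Two wires of one block repeat the signs of columns $i$ and $i+1$ on the sides of its rectangle. Inside the rectangle they are straight, or the induction hypothesis applies. If the first wire has the larger $\beta$, the sign is $+$ throughout the middle third. This wire then has the larger $y$ or the larger $y'$, so the sign is also $+$ on column $i$ or on column $i+1$. Monotonicity is preserved in both cases. ∎

### 3.2 The Graph $G_0$

Fix a sufficiently small $\eta>0$, and add the following curves across the root.

* For each wire $P$, add two *probes* $P^+$ and $P^-$, its vertical translates by $2\eta$ and $-2\eta$.
* Each vertical line that contains a column is also a *probe*. Its horizontal translates by $-2\eta$ and $2\eta$ are the left and right *guards* of its columns.
* Wires and guards are called *demands*. For each demand, add two *cuts*, its translates by $\pm\eta$ (vertical translates for a wire, horizontal ones for a guard).

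Demands and probes are called *tracks*, and are directed rightward or upward. The *class* of the wire labelled $(u,v,0)$ in the root, and of its translates, is $v-u$. All vertical curves form one further class.

Shifting a height difference by a small odd multiple of $\eta$ changes its sign only at those breakpoints where the sign was $0$. So Lemma 3.1 gives the following facts. A track crosses each cut at most once, and crosses no cut of its own class. All tracks of one class that cross a given cut do so in the same direction. Indeed, of two crossing non-vertical curves, the one of larger class passes from below to above, and the case of a vertical curve is clear.

Divide each box along its columns and along the vertical lines bounding the middle thirds of its slabs, and remove its children. The remaining rectangles are the *tiles* of the box. The *portals* are:

* the marks;
* the points where a non-vertical track meets a vertical side of a tile;
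* the points where a vertical track meets a horizontal side of a tile.

No portal lies on a cut. Let $\rho(x,y)$ be the number of cuts that separate the portals $x$ and $y$.

A cut meets a tile in at most one segment. By Lemma 2.2, we can therefore fill each tile with a graph that realizes $\rho$ on the portals of its boundary. Take the union of these graphs. To each endpoint $s$ of a track, attach a pendant *boundary terminal* $\hat s$ by an edge of length $1$.

The result is a connected graph $G_0$ with at most $12N$ boundary terminals. We draw it in a slightly larger rectangle, whose boundary it meets exactly in these terminals.

Finally, a *pin* is a pair $(T,x)$ of a probe and a mark, of one of three kinds:

* $T=P^+$, where $P$ is in the top lane $w=W-1$ of a box, and $x$ is the mark just above its gate on a column of that box;
* $T=P^-$, where $P$ is in the bottom lane $w=0$ of a box, and $x$ is the mark just below its gate on a column of that box;
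* $T$ is vertical and passes through $x$.

The class of a pin is the class of its probe.

**Lemma 3.2.** *For each class $c$ there is a function $\Phi_c$ on the portals, with values between $0$ and the number of cuts, such that*
$$d_{G_0}(x,y)\ \ge\ \rho(x,y)\ \ge\ \Phi_c(x)-\Phi_c(y).$$
*The second inequality is strict if a cut of class $c$ separates $x$ from $y$. Both are equalities if $x$ is the start of a track $T$ of class $c$, and either $y$ is the end of $T$ or $(T,y)$ is a pin.*

*Proof.* The first inequality follows from the triangle inequality for $\rho$.

Each cut outside class $c$ has a side that tracks of class $c$ may leave but never enter. Let $\Phi_c(x)$ count the cuts for which $x$ is on that side. This gives the second inequality and the claim about strictness.

Consecutive portals on a track lie on a common tile. If the track has class $c$, their distance is therefore exactly the drop in $\Phi_c$. This proves the equalities when $y$ lies on $T$. For a pin $(P^\pm,y)$, the mark $y$ shares a tile with the point where $P^\pm$ crosses its column, and no cut separates the two. ∎

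**Lemma 3.3.** *The treewidth of $G_0$ is $O(q^2m\cdot\max_j n_jW_j+q^{h+1})$.*

*Proof.* Let $\Pi(B)$ be the set of portals on the tiles of a box $B$ of level $j$. The vertical sides of these tiles lie on $O(q)$ lines.

A column has $O(qm\,n_jW_j)$ points and marks. Each of its points is used by at most three blocks of an adjacent slab. So each of the $O(q)$ lines carries $O(qm\,n_jW_j)$ marks and portals of non-vertical tracks. Each of the $O(q^h)$ vertical tracks meets $O(q)$ horizontal sides. Hence $|\Pi(B)|$ obeys the stated bound.

Tiles of two different boxes meet only if one box is a child of the other. Use the sets $\Pi(B)$ as bags on the tree of boxes. For each tile of $B$, attach the tree decomposition from Lemma 2.2, with $\Pi(B)$ added to every bag. Pendant vertices do not increase the treewidth. ∎

## 4 A Lower Bound of $k^{4-o(1)}$

Let $D$ exceed both the diameter of $G_0$ and the number of cuts. An *extension* $G$ of $G_0$ is obtained by adding a set $Z$ of new terminals. Each is joined to one or more marks, and to nothing else, by edges with lengths in $[2D,3D]$.

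A shortest path between boundary terminals contains no other terminal, since boundary terminals are pendant and the new edges are long. A shortest path from a boundary terminal to $z\in Z$ has length at most $4D$, so it contains no other vertex of $Z$. Both facts are expressed by strict inequalities between terminal distances. They therefore also hold in every distance-preserving minor $G'$ of $G$.

Fix such a $G'$. For every demand, choose a shortest path in $G'$ between its two boundary terminals, and make these choices consistently. We call this path the *route* of the demand.

Let $H$ be obtained from $G_0$ by contracting each branch set that contains no vertex of $Z$. Then $G'-Z$ is a subgraph of $H$, and so are all the routes. Like $G_0$, the graph $H$ is drawn in a rectangle whose boundary it meets exactly in the boundary terminals, at their original positions. Each route thus has two sides: above and below for a wire, left and right for a guard. We identify each mark with its image in $H$.

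The *$c$-pattern* of a vertex of $H$ records, for each demand of class $c$, whether the vertex lies on its route and otherwise on which side. A pin $(T,x)$ of class $c$ *holds* if $x$ has the same $c$-pattern as the boundary terminal at the start of $T$.

Theorem 1.3 follows from three lemmas, which are proved afterwards. Let $L$ be the number of leaves, so that $(q^2/4)^h\le L\le q^{2h}$.

**Lemma 4.1.** *If every pin holds, then $|V(G')|\ge LW_h^2$.*

**Lemma 4.2.** *Let $(T,x)$ be a pin of class $c$, and let $z\in Z$ be adjacent to $x$. Suppose there is a constant $\Lambda$ such that every edge $zy$ has length $\Lambda+\Phi_c(y)$. Then some mark adjacent to $z$ in $G$ has the same $c$-pattern as the boundary terminal at the start of $T$.*

**Lemma 4.3.** *If $m=1$, then each non-vertical probe belongs to at most $2^{h+1}q^2$ pins, and each vertical probe to at most $2qN$ pins.*

*Proof of Theorem 1.3.* Take $m=1$. Partition the pins into *batches*. The pins of a batch must have the same class, be of the same kind, and use distinct probes. A batch has at most $N$ pins. There are fewer than $2N$ non-vertical classes, so by Lemma 4.3, $O(2^hq^2N)$ batches suffice.

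Consider a batch of class $c$, and number its pins $(T_i,x_i)$ for $i\in[J]$. For each of the $\lceil\log_2N\rceil$ bit positions, and each value of that bit that occurs, add a terminal to $Z$. Join it to every $x_i$ whose index $i$ has that value in that position, by an edge of length $2D+\Phi_c(x_i)$. Doing this for all batches defines $G$.

We claim that every pin holds, in every distance-preserving minor. Let $\pi_i$ be the $c$-pattern of the boundary terminal at the start of $T_i$. Any two probes of the batch are separated by a demand of class $c$. Hence $\pi_0,\dots,\pi_{J-1}$ are distinct.

By Lemma 4.2, for each $i$ and each bit position there is an index $i'$ that agrees with $i$ in that position and whose mark $x_{i'}$ has pattern $\pi_i$. In particular, each of the $J$ patterns is attained by one of the $J$ indices, and hence by exactly one. The unique index attaining $\pi_i$ then agrees with $i$ in every position, so it equals $i$. This proves the claim.

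Lemma 4.1 now gives $|V(G')|\ge q^{4h}/4^h$.

The number of terminals is $O(2^hq^2N\log N)$. Since $n_jW_j\le N$, Lemma 3.3 bounds the treewidth of $G$ by $|Z|+O(q^2N)$. As $N=2(2q)^h$, both quantities are at most $C8^hq^{h+3}$ for an absolute constant $C$.

Given a large $k$, put $\lambda=\sqrt{\log_2k}$. Choose a prime $q\in[2^\lambda,2^{\lambda+1}]$, and the largest $h$ with $C8^hq^{h+3}\le k$. Then $h\le\lambda$, and
$$q^h>\frac{k}{C8^{h+1}q^4}=k/2^{O(\lambda)} .$$
Hence $|V(G')|\ge k^4/2^{O(\lambda)}$. Adding isolated terminals brings their number to exactly $k$. ∎

*Proof of Lemma 4.2.* Let $s'$ be the start of $T$. Consider a demand of class $c$ from $s$ to $t$. One of its two cuts runs between it and $T$, and so separates $s'$ from $t$. By Lemma 3.2,
$$\begin{aligned}
d_G(\hat s,\hat t)&=2+\Phi_c(s)-\Phi_c(t), & d_G(\hat s',z)&\le1+\Lambda+\Phi_c(s'),\\
d_G(\hat s',\hat t)&>2+\Phi_c(s')-\Phi_c(t), & d_G(\hat s,z)&\ge1+\Lambda+\Phi_c(s).
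\end{aligned}$$
By Lemma 2.1, a shortest $\hat s'$–$z$ path in $G'$ avoids the routes of all demands of class $c$.

Follow this path in $H$. Continue, if necessary, inside the branch set of $z$, until a mark adjacent to $z$ is first reached. That branch set is connected, contains no other terminal, and meets no route. We obtain a path in $H$ from $\hat s'$ to a mark adjacent to $z$ that avoids all routes of class $c$. Its two ends have the same $c$-pattern. ∎

*Proof of Lemma 4.3.* Fix a wire. Call a non-leaf box *good* if the wire crosses it in the top lane and with $v\equiv-1\pmod q$. Since $w'=W\delta+w$, the wire is in the top lane of a child only if the parent is good.

The wire crosses at most one child in each slab. If the child in slab $i$ is not a leaf, then $q$ divides $n'$, so
$$v'=a+(i+1)b-n'-o\equiv a+(i+1)b-i^2\pmod q .$$
As $q$ is prime, this is $-1$ for at most two values of $i$. A good box therefore has at most two good children, and there are fewer than $2^h$ good boxes.

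The wire is thus in the top lane of at most $1+2^hq$ boxes, each with at most $q$ columns. The bottom lane is handled in the same way, with residue $0$ in place of $-1$.

A vertical probe contains columns of only one level $j$, and at most $q^j$ of them. It therefore contains at most $q^j\cdot2qn_j\le2qN$ marks. ∎

### 4.1 Counting the Vertices

It remains to prove Lemma 4.1. We first note that *disjoint guards, and disjoint wires, have disjoint routes*.

Let the two demands go from $s$ to $t$ and from $s'$ to $t'$, so that $s,t,t',s'$ are in cyclic order. Every cut splits the boundary of the root into two arcs. It therefore contributes at least as much to $\rho(s,t')+\rho(s',t)$ as to $\rho(s,t)+\rho(s',t')$. A cut running between the two demands contributes strictly more. Lemmas 3.2 and 2.1 now give the assertion.

From now on a demand and its route have the same name. The words above, below, left and right are strict and refer to the drawing of $H$. By consistency, a wire consists of a part to the left of a given guard, a subpath on it, and a part to its right.

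The *zone* between a guard $U$ and a guard $U'$ to its right is the closed disc of points that are neither left of $U$ nor right of $U'$. For wires $P$ and $Q$, write $P\succ Q$ in a zone if every point of the zone is below $P$ or above $Q$.

This relation is transitive, passes to smaller zones, and implies that $P$ and $Q$ do not meet in the zone. Conversely, if they do not meet in the zone, then $P\succ Q$ or $Q\succ P$, according to which of them meets $U$ higher.

**Lemma 4.4.** *Suppose that a point left of $U$ and a point right of $U'$ are both below $P$ and above $Q$. Then $P\succ Q$ in the zone between $U$ and $U'$.*

*Proof.* If $P$ both starts and ends above $Q$, the wires are disjoint by Lemma 3.1. Their routes are then disjoint too, and we are done. Otherwise, by left–right symmetry, assume that $P$ starts at or below the start of $Q$.

Let $P_0$ and $Q_0$ be the initial segments of the routes, up to their first vertices $x_P$ and $x_Q$ on $U$. They cross the disc $\Delta$ to the left of $U$. Their intersection is empty or connected, so their union is a forest. The given point in $\Delta$ can therefore be joined to the boundary of $\Delta$ by an arc that avoids $P_0\cup Q_0$.

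Thus some boundary point of $\Delta$ is below $P_0$ and above $Q_0$. This is possible only if $x_P$ is strictly higher on $U$ than $x_Q$. It follows that $P_0$ and $Q_0$ meet at a vertex left of $U$.

The common subpath $P\cap Q$ cannot extend from that vertex to $U$, because its first vertex on $U$ would be both $x_P$ and $x_Q$. So $P$ and $Q$ do not meet in the zone, and $P$ meets $U$ higher. ∎

*Proof of Lemma 4.1.* The *zone of a child* in slab $i$ is the zone between the right guard of column $i$ and the left guard of column $i+1$. The zone of the root is the whole rectangle. The zone of a child lies in that of its parent, and children in different slabs have disjoint zones.

The vertical pins put every mark on its original side of every guard. In particular, the marks of a box lie in its zone.

We prove the following statement by induction from the root, where it is vacuous.

$(*)$ *In the zone of a box, the wires of each ribbon are ordered by $\succ$ according to their lanes.*

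Assume $(*)$ for a box $B$.

*Step 1: adjacent marks.* The mark just above the gate of a ribbon is above its top lane, because the corresponding pin holds. By $(*)$, it is above all wires of the ribbon. Likewise, the mark just below the gate is below all of them.

In Steps 2 and 3, $B$ is not a leaf.

*Step 2: wires of equal slope.* Consider the zone between the right guard of column $1$ and the left guard of column $r$. We claim that in this zone the wires of each slope $b$ are ordered by $\succ$ according to $W'a+w'$.

It suffices to compare consecutive wires. If they belong to one ribbon, use $(*)$. Otherwise they occupy adjacent gates on column $1$ and on column $r$. By Step 1, the two marks between these gates satisfy the hypothesis of Lemma 4.4. This proves the claim.

A ribbon of a child consists of the wires with a fixed $(a,b)$, and their lanes are the values $w'$. So $(*)$ holds for the children of $B$, and the induction is complete.

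*Step 3: children in the same slab.* Let $2\le i\le r-1$ and $qn'\le Y\le2qn'$. Let $x$ be the mark between the points $W'Y-1$ and $W'Y$ of column $i$. It lies in the zone of Step 2. Consider any wire $(a,b,w')$ of $B$.

* If $a+ib<Y$, then the wire $(Y-1-ib,\,b,\,W'-1)$ exists and uses the gate just below $x$. By Steps 1 and 2, $x$ is above $(a,b,w')$.
* If $a+ib\ge Y$, then the wire $(Y-ib,\,b,\,0)$ exists and uses the gate just above $x$. In the same way, $x$ is below $(a,b,w')$.

Now take two children in slab $i$, with offsets $o_1<o_2$. By (3), the above applies to $Y=o_2$ on column $i$ and to $Y=o_2+n'$ on column $i+1$. Both marks are above all wires of the first child and below all wires of the second. By Lemma 4.4, no wire of the first child meets a wire of the second in their common zone.

*Step 4: leaves.* In a leaf, take a wire $P$ of ribbon $(1,0)$ and a wire $Q$ of ribbon $(0,1)$. By Step 1, the mark of the first column is below $P$ and above $Q$. The mark of the second column is above $P$ and below $Q$. So neither $Q\succ P$ nor $P\succ Q$ holds in the zone of the leaf, and the two routes share a vertex in that zone.

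By $(*)$, the $W_h^2$ choices of $(P,Q)$ give distinct vertices. Two different leaves descend from different children of some box. If these children lie in different slabs, their zones are disjoint. If they lie in the same slab, Step 3 applies. So different leaves give different vertices.

All these $LW_h^2$ vertices lie on routes, and hence belong to $G'$. ∎

## 5 Bounds for Graphs of Treewidth $p$

As in [KZ12], we pass to more terminals by taking disjoint copies. A distance-preserving minor of a disjoint union contains a distance-preserving minor of each part, so lower bounds add up. We pad with isolated terminals when needed.

### 5.1 A Lower Bound of $p^{3-o(1)}k$

*Proof of Theorem 1.4.* Take $\lfloor k/p\rfloor$ copies of the graph of Theorem 1.3 with $p$ terminals. The union has treewidth at most $p$. It requires at least $\frac{k}{2p}\cdot p^4/2^{O(\sqrt{\log p})}$ vertices. The upper bound is proved in [KZ12]. ∎

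### 5.2 A Lower Bound of $\Omega(p^2k)$ for Planar Graphs

Here every mark receives its own terminal, and we use the parameter $m$ to keep the number of marks small.

*Proof of Theorem 1.5.* Fix a prime $q\ge37$ so large that $m=\lfloor q/16\rfloor$ satisfies $qm^2\ge q^{3-\varepsilon}$. Constants below may depend on $q$.

Extend $G_0$ by attaching a pendant terminal to every mark, with an edge of length $2D$. The resulting graph is planar. The hypothesis of Lemma 4.2 is automatic for a terminal with one neighbor, so every pin holds. By Lemma 4.1, every distance-preserving minor has at least $LW_h^2$ vertices.

Let $L_j$ be the number of boxes of level $j$. Then
$$L_{j+1}n_{j+1}\ \ge\ \frac{q^2/4}{2qm}\,L_jn_j\ \ge\ 2L_jn_j .$$
The number of terminals is therefore $k_0=O(\sum_jL_jn_j)=O(L)$. Since $m\ge2$, the product $n_jW_j=N(m/2)^j$ is largest at $j=h$. By Lemma 3.3, the treewidth is at most $C'W_h$ for a constant $C'$.

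For bounded $p$ the theorem is trivial, so let $p$ be large. Choose the largest $h$ with $C'W_h\le p$. Then $W_h=\Theta(p)$, and
$$k_0=O(q^{2h})=O\big(p^{2/(3-\varepsilon)}\big).$$
For large $p$ this is at most $p^{2/(3-2\varepsilon)}\le k$. The union of $\lfloor k/k_0\rfloor$ copies is planar and has treewidth at most $p$. It requires $\Omega(k/L)\cdot LW_h^2=\Omega(p^2k)$ vertices. ∎

**Remark 5.1.** Our graphs have edges of length zero. The proofs use the lengths only through finitely many strict inequalities between terminal distances. The lower bounds therefore survive when a small positive constant is added to all lengths.

Two gaps remain. We do not know whether the factor $2^{O(\sqrt{\log p})}$ in Theorem 1.4 can be removed. For planar graphs of treewidth $p\le k$, the answer lies between $\Omega(p^2k)$ and $O(p^3k)$.
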